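# Anderson localization in the spectral tails of the constant-degree Erdős–Rényi graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $d>1$. We prove that the adjacency matrix of $G(N,d/N)$ is exponentially localized at all energies above a constant. This covers a positive proportion of the spectrum, whereas Hiesmayr and McKenzie localized the top $(\log N)^{o(1)}$ eigenvectors. We deduce dynamical localization, and pure point spectrum for the Poisson Galton–Watson tree outside a bounded interval. We also show that the top $N^{k/(k+1)-\varepsilon}$ eigenvectors have at most $k$ localization centres, and that the corresponding energy threshold is sharp for every $k$.

## 1. Introduction

Throughout, $d>1$ is fixed, $G=G(N,d/N)$ has adjacency matrix $A$, and $\mathfrak u=\log N/\log\log N$. We write "whp" for "with probability $1-o(1)$", and PGW for the Galton–Watson tree with Poisson$(d)$ offspring.

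### Previous results

Krivelevich and Sudakov [KS] showed that the largest eigenvalue is $(1+o(1))\sqrt{\mathfrak u}$. For a range of degrees including every constant, Hiesmayr and McKenzie [HM] proved that:

- the top $e^{\log^{1/8}N}$ eigenvalues are determined by small balls around high-degree vertices, up to $O(\mathfrak u^{-11/6})$ for fixed $d$, and have Poisson statistics;
- the top $(\log N)^{o(1)}$ eigenvectors are each localized around one vertex.

To my knowledge, this is the best previous localization theorem for fixed $d$.

For growing degree, Alt, Ducatez and Knowles treated the edge when $d\gg(\log\log N)^4$ [ADK23]. They localized the top $N^\mu$ eigenvectors, $\mu<1/24$, in the sparse regime with $d\gg\sqrt{\log N}\log\log N$ [ADK24]. Their preprint [ADK26] concerns quantum dynamics; I have not had access to its full text and make no comparison with it. Buc-d'Alché and Knowles [BK] treat inhomogeneous graphs of bounded mean degree, but need maximal degree much larger than $\mathfrak u$.

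For the PGW tree, the mean spectral measure has a dense set of atoms [Sa] and a continuous part [BSV]. For large $d$ there is absolutely continuous spectrum [AB].

### New results

Many eigenvalues of $A$ have large multiplicity, so a localization theorem must specify a basis. Let $P_\lambda$ be the eigenprojection of $\lambda$. Delete every edge $xy$ with $P_\lambda\delta_x=P_\lambda\delta_y=0$, and call the resulting components *$\lambda$-blocks*. Restriction to a block preserves the eigenspace.

A unit eigenvector is *primitive* if it is supported on one block. There is always an orthonormal eigenbasis of primitive vectors, and the unit eigenvectors of a simple eigenvalue are primitive.

**Theorem 1 (localization).** For every $D\ge3$ there are constants $E_0,C>0$ and $c\in(0,1)$, and events $\Omega$ of probability $1-o(1)$, with the following properties. On $\Omega$, each vertex $x$ lies in a connected set $U_x$, and
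$$|U_x|\le N^{1/D},\qquad \mathbb E\Big[1_\Omega\sum_x|U_x|^De^{c\operatorname{diam}U_x}\Big]\le CN .$$
On $\Omega$, if $\psi$ is any primitive eigenvector with $|\lambda|\ge E_0$ and $x$ maximizes $|\psi|$, then
$$\sum_{y\notin U_x}e^{D\operatorname{dist}(x,y)}|\psi(y)|\le\tfrac12 .$$
Moreover, $\psi$ has $\ell^1$ norm at most $N^{-D}$ outside a connected set of at most $N^{1/D}$ vertices.

Terms at infinite distance are omitted from such sums. The giant component has $\Theta(N)$ eigenvalues above $E_0$, by interlacing with its pendant stars.

**Corollary 2.**

(a) *Dynamical localization:*
$$\mathbb E\Big[1_\Omega\sum_{x,y}e^{\frac c2\operatorname{dist}(x,y)}\sup_{t\in\mathbb R}\big|\big(e^{itA}1_{|A|\ge E_0}\big)(x,y)\big|\Big]=O(N).$$

(b) Almost surely, the adjacency operator of the PGW tree has pure point spectrum outside $[-E_0,E_0]$.

Write $\partial y$ for the set of neighbours of $y$, and $\lambda_r(y)$ for the largest eigenvalue of the ball of radius $r$ around $y$.

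**Theorem 3 (number of centres).** Fix an integer $k\ge1$ and $\alpha>0$.

(a) If $\alpha>1/(k+1)$, then whp every primitive eigenvector with $\lambda^2\ge\alpha\mathfrak u$ has a set $Y$ of at most $k$ vertices such that
$$\Big\|\psi-\sum_{y\in Y}\psi(y)\big(\delta_y+\lambda^{-1}1_{\partial y}\big)\Big\|\le\mathfrak u^{-1/2+o(1)},\qquad|\psi(w)|\le\Big(\frac C{|\lambda|}\Big)^{\operatorname{dist}(w,Y)}+N^{-10}\quad\text{for all }w.$$
For each $\varepsilon>0$, a suitable $\alpha$ covers the $N^{k/(k+1)-\varepsilon}$ largest and smallest eigenvalues.

(b) If $\alpha>1/2$, then whp every eigenvalue of a connected component with $\lambda^2\ge\alpha\mathfrak u$ is simple in that component. For some vertex $y$ and each fixed $r\ge1$,
$$\pm\psi=\frac1{\sqrt2}\Big(\delta_y+\frac{\operatorname{sgn}\lambda}{\sqrt{\deg y}}1_{\partial y}\Big)+O(\mathfrak u^{-1/2+o(1)}),\qquad|\lambda|=\lambda_r(y)+O(\mathfrak u^{1/2-r+o(1)}).$$

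(c) If $\alpha<1/(k+1)$, then whp the conclusion of (a) fails in the giant component.

Thus both the local description of eigenvalues and the one-centre localization of [HM] extend to $N^{1/2-\varepsilon}$ eigenvalues. We do not treat $d\le1$ or varying $d$, extend the Poisson statistics, or optimize $E_0$.

### Method and conventions

The Green function of a tree has an expansion in $1/z$ with integer coefficients. Prescribing its value therefore prescribes sphere sizes, which is unlikely. This gives estimates at a fixed energy. An eigenvector with two distant peaks forces its eigenvalue so close to the spectra of two nearly independent local graphs that those estimates apply. No lower bound on level spacings in $G$ is needed.

Comparing two independent regions is an idea from multiscale analysis [DK]. Expansion in local statistics is used in [HM], and level-by-level anticoncentration in [ADK24]. Theorem 3 uses the star decomposition of [KS] and a version of the tuning forks of [ADK21].

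Always $\operatorname{Im}z>0$, and $\Gamma=\Gamma^H=(z-A_H)^{-1}$ is the resolvent of the finite graph $H$ under discussion. Paths are self-avoiding, and $\operatorname{st}(v)=\{v\}\cup\partial v$. We use three standard facts.

* **Ward's inequality:** $\|\Gamma\delta_a\|^2\le|\Gamma(a,a)|/\operatorname{Im}z$.
* **Green's identity:** for a vertex set $V$,
$$\sum_V\big(\tilde f\,(z-A)f-f\,(z-A)\tilde f\big)=\sum_{w\in V,\ w'\in\partial w\setminus V}\big(f(w)\tilde f(w')-f(w')\tilde f(w)\big).$$
* **The Palm formula:** let $F$ be a finite rooted tree. The expected number of rooted embeddings of $F$ in a PGW tree for which an event occurs is $d^{|F|-1}$ times the probability of that event for $F$ with an independent PGW tree rooted at each vertex.

## 2. Galton–Watson trees at a fixed energy

In a finite rooted tree, let $g_w$ be the diagonal resolvent entry at $w$ of the subtree formed by $w$ and its descendants. Then
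$$g_w=\Big(z-\sum_{w'\text{ child of }w}g_{w'}\Big)^{-1}.$$
Call $w$ *large* if $|g_w|>1$.

Fix integers $m\ge4$ and $S$. A tree is *tall* if its height is at least $m$. It is *calm* if it has at most $S$ vertices of depth at most $m$, and no large vertex at depth $m$. For $|z|\ge2S+8$, a calm tree has $|g_w|\le2/|z|\le1/4$ at all depths less than $m$.

A *comb* is a path $v_1,\dots,v_\ell$ with independent PGW trees $T_i$ rooted at $v_i$, each truncated at a deterministic depth at least $m$. Let $\xi_i$ be the sum of $g_w$ over the children of $v_i$ in $T_i$. If $T_i$ is calm, then $|\xi_i|\le1$. A pair $(u_0,u_1)\ne0$ generates the sequence
$$u_{i+1}=(z-\xi_i)u_i-u_{i-1}.\tag{1}$$

**Lemma 4.** Let $|z|$ be large in terms of $m$ and $S$, and fix $(u_0,u_1)\neq0$. In a comb of length $m$, let $\mathcal E$ be the event that all $T_i$ are calm and $|u_{m+1}|\le4|u_m|$. Then:

(a) $\mathbb P(\mathcal E)\le(2d)^{3-m}$;

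(b) $\mathbb P(\mathcal E,\text{ at least }2h+2\text{ of the }T_i\text{ are tall})\le h^{-h/2}$ for every integer $h\ge1$.

*Proof.* On $\mathcal E$, backward induction shows that the ratios $t_i=u_i/u_{i-1}$ are defined and satisfy $t_i=(z-\xi_i-t_{i+1})^{-1}$ and $|t_i|\le1$ for $i\le m$.

Put $k=m-2$, and let $A_k$ be the adjacency matrix of the ball of radius $k$ around $v_1$. The recursions give
$$u_1/u_0=(z-A_k-V)^{-1}(v_1,v_1)=\sum_{j\ge0}\omega_jz^{-j-1},\qquad\omega_j=(A_k+V)^j(v_1,v_1).$$
Here $V$ is diagonal, supported at distance $k$, and bounded by $S+1$. Thus $|\omega_j|\le\Lambda^j$ with $\Lambda=2S+4$. For $j\le2k$, the number $\omega_j$ is the integer counting closed walks of length $j$ at $v_1$.

These integers are the same for all outcomes in $\mathcal E$. Indeed, if two expansions of $u_1/u_0$ first differed at $j\le2k$, we would have $1\le\sum_{i\ge1}2\Lambda^{j+i}|z|^{-i}<1$.

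Let $Z_j$ be the size of the sphere of radius $j$ around $v_1$, and write $\pi(\mu,i)=e^{-\mu}\mu^i/i!$. Given the ball of radius $j-1$, the variable $Z_j-1$ is Poisson$(dZ_{j-1})$, and $\omega_{2j}-Z_j$ is determined. So only one value of $Z_j$ is compatible with $\mathcal E$. Successive conditioning gives
$$\mathbb E[1_{\mathcal E}/\Theta]\le1,\qquad\Theta=\prod_{j=1}^k\pi(dZ_{j-1},Z_j-1).$$
It therefore suffices to bound $\Theta$. Stirling's formula gives $\pi(\mu,i)\le\frac12i^{-1/2}$ for $i\ge1$, and $\pi(\mu,i)\le\mu^{-1/2}$ for all $i$. Since $\pi(\mu,i-1)=(i/\mu)\pi(\mu,i)$,
$$\Theta=d^{1-k}Z_{k-1}\Big(\prod_{j<k}\pi(dZ_{j-1},Z_j)\Big)\pi(dZ_{k-1},Z_k-1)\le(2d)^{1-k}.$$
This proves (a). In (b), at least $h$ tall trees have index at most $m-h-2$. Hence $Z_{j-1}\ge h$ for $m-h-2\le j\le k$, and $\Theta\le h^{-h/2}$. ∎

**Lemma 5.** For every $p>0$ there is $E$ such that, for $|z|\ge E$, the root of a PGW tree truncated at any depth is large with probability at most $p$.

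*Proof.* In this proof fix $m$ with $d^m(2d)^{3-m}\le1/2$. Let $Z$ be the number of vertices of depth at most $2m$ in the untruncated tree. We may assume $p\,\mathbb EZ^2\le1/4$. Choose $S$ with $\mathbb P(Z>S)\le p/4$, and then $E$ from Lemma 4.

We induct on the truncation depth. If it is at most $2m$ and $Z\le S$, no vertex is large. For greater depths, suppose that $Z\le S$ and the root is large. Then some vertex $v_0$ at depth $m$ is large. Let $v_1,\dots,v_m$ be its successive ancestors, and $T_i$ their side trees.

If some $T_i$ is not calm, there are two large vertices at depths in $[1,2m]$, neither an ancestor of the other. By the Palm formula and induction, this has probability at most $p^2\mathbb EZ^2\le p/4$.

Otherwise take $(u_0,u_1)=(g_{v_0},1)$. Then $u_i/u_{i+1}=g_{v_i}$, so $\mathcal E$ occurs. Under the Palm measure, $g_{v_0}$ is independent of the comb. The expected number of such $v_0$ is therefore at most $d^mp(2d)^{3-m}\le p/2$. The three bounds sum to $p$. ∎

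Consequently, for any $m$ and $p$, we can choose $S$ and then a lower bound on $|z|$ so that each tree of a comb is calm with probability at least $1-p$.

Call an index $i$ *bad* for a sequence (1) if $T_i$ is tall and either $T_i$ is not calm or $|u_i|\le4|u_{i-1}|$. At a tall index that is not bad,
$$|u_{i-1}|\le|u_i|/4,\qquad|u_i|\le|u_{i+1}|/4.\tag{2}$$

**Lemma 6.** For $\varepsilon\in(0,1)$ and $K>0$ there are $m,S,E_1,L_0$ with the following property. Let $|z|\ge E_1$ and $L\ge L_0$. For a comb of length at most $L$ and fixed $(u_0,u_1)\ne0$, the probability of at least $\varepsilon L$ bad indices is at most $e^{-KL}$.

*Proof.* Let $m\ge40/\varepsilon$ and $h=\lfloor\varepsilon m/20\rfloor$. A bad index $i$ is of one of four kinds:

1. $i\le m$;
2. fewer than $2h+2$ of $T_{i-m},\dots,T_{i-1}$ are tall;
3. one of $T_{i-m},\dots,T_i$ is not calm;
4. the event of Lemma 4(b) occurs in the window $[i-m,i-1]$.

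Any $m$ consecutive indices include at most $2h+2$ tall indices of the second kind. So, for large $L$, each of the first two kinds contributes less than $\varepsilon L/4$.

If the third kind contributes $\varepsilon L/4$, then at least $\varepsilon L/(8m)$ trees are not calm. If the fourth does, its event occurs in at least $\varepsilon L/(4m)$ disjoint windows. The initial data of a window depend only on earlier trees. Hence the probability in question is at most
$$2^Lp^{\varepsilon L/(8m)}+2^Lh^{-h\varepsilon L/(8m)}.$$
Choose $m$ large, using $h/m\ge\varepsilon/40$, and then $p$ small. ∎

A vertex of a graph is a *junction* if three of its edges are first edges of paths of length $m$ starting there.

Given an integer $\kappa\ge1$, a constant $Q\ge1$ and an integer scale $s$, put
$$R=5\kappa s,\qquad M=M_s=e^{Qs}.$$
Let $T$ be a finite rooted tree. Its *inner* vertices are those of depth at most $R$. Let $H$ be $T$ or $T+e$, where $e$ is a new edge between inner vertices. An *inner path* is a path of $H$ on inner vertices.

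Call $H$ *$z$-regular* if there is a vertex set $\mathcal G$ such that:

* **(R1)** $|\Gamma(a,a)|\le1$ for all $v\in\mathcal G$ and $a\in\operatorname{st}(v)$.
* **(R2)** Every inner path has fewer than $s/10$ off-cycle junctions outside $\mathcal G$.
* **(R3)** If $v,w\in\mathcal G$ are joined by an inner path with at least $s$ off-cycle junctions, then $|\Gamma(a,a')|\le1/M$ for all $a\in\operatorname{st}(v)$ and $a'\in\operatorname{st}(w)$.

It is *strongly* $z$-regular if the resolvent bounds in (R1) and (R3) can be halved.

**Proposition 7.** Given $\kappa,Q$, there are $m,E_1,n_0$ with the following property. Let $s\ge n_0$ and $|z|\ge E_1$, and let $T$ be a PGW tree truncated at depth $2R$. With probability at least $1-M^{-20}$, the tree $T$ and all the graphs $T+e$ are strongly $z$-regular.

*Proof.* Let $\mathcal G$ consist of the off-cycle vertices $v$ with $|\Gamma(a,a')|\le1/2$ for all $a,a'\in\operatorname{st}(v)$. Then (R1) holds.

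Consider an inner path $\gamma$, and possibly an edge $e$. The subtree $F$ spanned by the root and the ends of $\gamma$ and $e$ has at most $4R$ edges. There are $R^{O(1)}$ shapes for $(F,e,\gamma)$. By the Palm formula, at the cost of a factor $R^{O(1)}d^{4R}$, we may fix the shape and attach independent truncated PGW trees to $F$.

Call an internal vertex of $\gamma$ *ordinary* if it is off the cycle and has degree two in $F+e$. At any other off-cycle internal vertex, a branch of $F+e$ leads to the root or to the cycle. Thus at most four off-cycle vertices of $\gamma$ are not ordinary, and the ordinary vertices form at most three runs. Each run is a comb of length at most $25\kappa s$, in which every junction has a tall tree. We apply Lemma 6 with $L=25\kappa s$ and $\varepsilon L=s/100$.

*Proof of (R2).* For a run $v_1,\dots,v_\ell$, let $v_0$ be the preceding vertex. Its *left sequence* starts from $(\Gamma^{H-v_1}(v_0,v_0),1)$, which is independent of the run. It satisfies $u_{i-1}/u_i=\Gamma^{H-v_i}(v_{i-1},v_{i-1})$. Define the *right sequence* in the opposite direction.

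Suppose that a tall index $i$ is bad for neither sequence. The neighbours $a$ of $v_i$ lie in different components of $H-v_i$. Their Green functions $\hat g_a=\Gamma^{H-v_i}(a,a)$ satisfy $|\hat g_a|\le1/4$ and $\sum|\hat g_a|\le2$. The Schur complement formula gives $|\Gamma(v_i,v_i)|\le1/4$ and
$$\Gamma(a,v_i)=\hat g_a\Gamma(v_i,v_i),\qquad\Gamma(a,a')=1_{a=a'}\hat g_a+\hat g_a\hat g_{a'}\Gamma(v_i,v_i).$$
So $v_i\in\mathcal G$. If all left and right sequences have fewer than $s/100$ bad indices, (R2) follows, because $6s/100+4<s/10$.

*Proof of (R3).* Let the ends $v,w$ of $\gamma$ lie in $\mathcal G$. Its first and last edges $vv'$ and $w'w$ are bridges. Let $J$ be the component of $H-v-w$ between them. A *solution* is a function on $J\cup\{v,w\}$ with $(z-A_H)u=0$ on $J$. By Green's identity, the Wronskian of two solutions,
$$W(u,u')=u(x)u'(x')-u(x')u'(x),$$
is the same on all bridges $(x,x')$ of $\gamma$, oriented from $v$ to $w$.

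For $a\in\operatorname{st}(v)$ and $a'\in\operatorname{st}(w)$, the functions
$$f=\Gamma\delta_a+1_{a=v'}\delta_v,\qquad\tilde f=\Gamma\delta_{a'}+1_{a'=w'}\delta_w$$
are solutions. Green's identity on the side of $vv'$ containing $v$ gives $W(f,\tilde f)=\Gamma(a,a')$. We have $|f|\le2$ on the first edge and $|\tilde f|\le2$ on the last. On each run, $f$ is a multiple of the right sequence and $\tilde f$ of the left sequence.

Between consecutive bridges of $\gamma$ lies a subgraph $J'$, entered at $x$ and left at $x'$. A solution on $J'$ equals $\Gamma^{J'}(\cdot,x)u_-+\Gamma^{J'}(\cdot,x')u_+$, where $u_\pm$ are its values at the two adjacent outside vertices. If $\Gamma^{J'}(x,x')=0$, then all Wronskians vanish and we are done. This requires $x\ne x'$, so it does not depend on the runs. Otherwise, nonzero data on the first or last edge extend uniquely to a solution. The data with which it enters a run are nonzero and independent of that run.

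Let $\theta=1/(512M)$. Use as initial data, at either end, all pairs $(1,\zeta)$ and $(\zeta,1)$ with $\zeta\in\theta\mathbb Z[i]$ and $|\zeta|\le2$. Outside an event of probability $O(M^2e^{-KL})$, these solutions and the left and right sequences each have fewer than $s/100$ bad indices in every run.

Approximating the direction of $f$ on the first edge, choose two forward solutions $u,u'$ from this list with
$$|W(u,u')|=\theta,\qquad|W(u,f)|\le4\theta,\qquad|W(u',f)|\le4\theta.$$
Choose two backward solutions for $\tilde f$ in the same way. Since $s-4>18s/100$, some ordinary junction $v_i$ is bad for none of these four solutions, nor for the left or right sequence.

Let $\|\cdot\|_i$ be the maximum modulus on the edge $v_iv_{i+1}$. By (2), along this edge $u,u'$ increase and $f$ decreases, each by a factor of at least four. Hence $\|u\|_i\|f\|_i\le2|W(u,f)|\le8\theta$, and likewise for $u'$. Since $\theta\le2\|u\|_i\|u'\|_i$, we obtain $\|f\|_i^2\le128\theta$. In the same way $\|\tilde f\|_i^2\le128\theta$. Therefore
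$$|\Gamma(a,a')|=|W(f,\tilde f)|\le256\theta=1/(2M).$$

The total failure probability is at most $R^{O(1)}d^{4R}M^2e^{-KL}$, which is less than $M^{-20}$ for $K$ large. ∎

## 3. Geometry of the random graph

Long unbranched paths carry little randomness, so we measure distance in junctions. Let $\rho(x,y)$ be the least number of junctions on a path of $G$ from $x$ to $y$, ends included. It is symmetric and satisfies the triangle inequality. For $r\ge1$ define:

* $\mathcal B(x,r)=\{y:\rho(x,y)\le r\}$;
* $I(x,r)$, the set of vertices within graph distance $m$ of $\mathcal B(x,r)$;
* the *piece* $X(x,r)$, formed by $x$ and all edges meeting $I(x,r)$.

The edges at $I$ decide which vertices in or next to $\mathcal B$ are junctions. This gives the *stopping property*: any graph containing $X$ and having no further edges at $I$ has the same piece at $x$. Also, we can explore $X$ by growing $\mathcal B$ one vertex at a time, exposing only pairs that meet $I$.

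Let $B\ge1000$ be an integer. For a large integer $C_1=C_1(d)$, set
$$\kappa=C_1B,\qquad b=C_1\log B,\qquad n_*=\lceil3B^{-1}\log N\rceil.$$
Call $x$ *$n$-tame* if $X(x,1000n)$ has at most $e^{bn}$ vertices, each within distance $\kappa n$ of $x$ in that graph.

**Lemma 8.** For every $B$ and $m$ there is $n_0$ such that, for large $N$ and $n_0\le n\le n_*$, a given vertex fails to be $n$-tame with probability at most $2e^{-Bn}$.

It matters that $\kappa$ and $b$ do not depend on $m$.

*Proof.* The expected number of $k$-vertex subtrees containing $x$ is at most $(ed)^k$. Given one, the number $Y$ of other edges meeting it satisfies $\mathbb Ee^Y\le e^{2dk}$. So there is $C_0=C_0(d)$ such that, with probability at least $1-e^{-t}$,
$$\sum_{v\in V}\deg v\le C_0(|V|+t)\quad\text{for all connected }V\ni x.\tag{3}$$
We use this with $t=Bn$.

The extinction probability of the PGW tree is less than $1/d$. Fix $q$ strictly between these two numbers. Condition on the presence of a given path of length $\ell=O(\log N)$ from $x$. From each of its vertices in turn, search to depth $m$ among unused vertices off the path, stopping if $N^{1/3}$ vertices are found.

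For large $N$, each search reaches depth $m$ with conditional probability at least $1-q$. A success at least $m$ steps from both ends gives a junction. The expected number of paths of length $\ell$ from $x$ with at most $c_0\ell$ junctions is therefore at most
$$d^\ell\binom{\ell+1}{\lfloor c_0\ell\rfloor+2m}q^{(1-c_0)\ell-2m}\le e^{-c_0\ell},$$
provided $c_0=c_0(d)$ is small and $\ell$ is large in terms of $m$. Take $\ell=\lceil Bn/c_0\rceil$. With probability at least $1-e^{-Bn}$, every path from $x$ with at most $1000n$ junctions is shorter than $\ell$.

Assume both events. Call a path from $x$ *extendable* if it can be prolonged by $m$ edges. If such a path has length at least $m$ and ends at a non-junction, it has at most one extendable one-step continuation.

Choose extendable continuations uniformly at random. A given extendable path is followed with probability at least $1/\prod\deg v$, where the product is over its junctions and its first $m$ vertices. If it has at most $1000n$ junctions and $n\ge m$, then (3) and the AM–GM inequality bound this product by $(C(d)B)^{1001n}$. So there are at most $\ell(C(d)B)^{1001n}$ such paths.

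Their ends, together with $x$, form a connected set, and $X(x,1000n)$ lies within distance $2m+1$ of it. Applying (3) a further $2m+1$ times proves tameness for $n\ge n_0$. ∎

**Choice of constants.** Given $D$, choose $B$ with $bD\le B/16$. Then $e^{bn_*}\le N^{1/(4D)}\le N^{1/10}$ for large $N$. Next choose $Q$ large in terms of $d,D,B$. Then take $m,E_1$ from Proposition 7, take $n_0$ large, and set $E_0=E_1+3$.

While an exploration has found at most $N^{1/10}$ vertices, it tests at most $N^{1/5}$ pairs of already discovered vertices. So it finds $j$ surplus edges in that time with probability at most $(dN^{-4/5})^j$. Hence whp:

* every vertex $x$ is $n_*$-tame, and $X(x,1000n_*)$ has at most one cycle;
* (3) holds for all connected sets with $t=2\log N$;
* every component has diameter at most $C_2\log N$, where $C_2=C_2(d)$ (by [RW]).

Call this event $\Omega_0$. On $\Omega_0$, if $x$ is $s$-tame with $s\le n_*$, then every path in $X(x,1000s)$ has length at most $4\kappa s+1<R$.

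## 4. Reference graphs

A cycle is *short* if it has at most $13n_*$ junctions. For $n_0\le s\le n_*$, call $X=X(v,20s)$ *admissible* if it has at most $e^{bs}$ vertices, no path of length $R$, at most one cycle, and no cycle when $s<n_*$.

For an admissible piece we build a *reference graph* $H(v,s)$.

1. If $X$ has a cycle, remove one of its edges by a fixed rule, choosing an edge disjoint from $\mathcal B(v,6s)$ when possible. This leaves a tree $\mathbf t$ rooted at $v$.
2. At each vertex of $X$ outside $I(v,20s)$, root a new PGW tree, independent of everything else. Truncate at total depth $2R$.
3. Restore the removed edge if the cycle is short and lies in $\mathcal B(v,20s)$.

Then
$$H(v,s)\text{ contains every edge of }G\text{ meeting }\mathcal B(v,6s).\tag{4}$$
Indeed, if all edges of the cycle meet this ball, the cycle's vertices are covered by two paths from $v$ with at most $6s+1$ junctions each. The cycle is then restored in step 3.

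For a finite graph $H'$, put
$$\mathcal Z_s(H')=\{\mu+2^{-k}(j+i):\ \mu\in\operatorname{spec}H',\ j,k\in\mathbb Z,\ k\ge0,\ |j|\le M_s\}\cap\{|z|\ge E_1+1\}.$$
For $n_0\le r\le s\le n_*$, call the pair $(v',r;v,s)$ *faulty* if $X(v',20r)$ and $X(v,20s)$ are admissible and vertex-disjoint, and one of the following holds:

* one of their reference graphs has more than $M_s$ vertices;
* $H(v,s)$ is not $z$-regular for some $z\in\mathcal Z_s(H(v',r))$.

**Lemma 9.** A given pair is faulty with probability at most $M_s^{-1/2}$.

*Proof.* Write $H,H'$ for the two references and $M=M_s$. Their expected sizes are at most $e^{bs}(2R+1)d^{2R}\le M^{1/4}$. So the first alternative has probability at most $2M^{-3/4}$.

*One energy.* Condition on the piece at $v'$ and on $H'$, and fix $z$ with $|z|\ge E_1$. A given admissible piece $X$ at $v$, disjoint from the first piece, has conditional probability at most
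$$(d/N)^{|X|-1}(1-d/N)^{|I|(N-2N^{1/10})}\le2(d/N)^{|X|-1}e^{-d|I|}.$$
Let $T$ be a PGW tree truncated at depth $2R$. Label its root $v$, and give the other vertices independent uniform labels in $[N]$. By the Palm formula, $(d/N)^{|X|-1}e^{-d|I|}$ is the expected number of label-preserving rooted copies of $\mathbf t$ in which the vertices of $I$ have no other children. Under the corresponding Palm measure, $T$ is distributed as in step 2.

By the stopping property, such a copy determines $X$ as the piece at the root of $T$ or of some $T+e$. So there are at most $|T|^2$ copies, counted over all $X$. By Proposition 7, the probability that the pieces are admissible and disjoint, $|H|\le M$, and $H$ is not strongly $z$-regular is at most $2M^{-18}$.

Apply this to the points $\mu+2^{-k}(j+i)$ of modulus at least $E_1$ with $|j|\le M$ and $0\le k\le k_0=\lceil M^4\rceil$. There are at most $3M^6$ of them. It remains to show that strong regularity at these points implies regularity for $k>k_0$.

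*An algebraic bound.* In a graph with at most $2M$ vertices, all gaps between distinct eigenvalues and all nonzero entries $P_\mu(a,a)$ are at least $\sigma=(4M)^{-4M^2}$.

To see this, let $\chi\in\mathbb Z[t]$ be the minimal polynomial of the adjacency matrix. It is monic with simple roots in $[-2M,2M]$, and its discriminant is a nonzero integer. This bounds the gaps. Also, $\chi'(\mu)P_\mu(a,a)$ is the value at $\mu$ of one integer polynomial, the same for all roots $\mu$. If it is nonzero, its product over the conjugates of $\mu$ is a nonzero integer. Since $|\chi'|\le(4M)^{2M}$ at each root and projection entries are at most one, the second bound follows.

*Small imaginary parts.* Apply these bounds to the disjoint union of $H$ and $H'$. Let $z=\mu+2^{-k}(j+i)\in\mathcal Z_s(H')$ with $k>k_0$, and let $z'=\mu+i2^{-k_0}$. Take the set $\mathcal G$ that works at $z'$. For $a$ as in (R1),
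$$P^H_\mu(a,a)\le2^{-k_0}|\Gamma_{z'}(a,a)|<\sigma,$$
so $P^H_\mu\delta_a=0$. All other eigenvalues are at distance at least $\sigma$ from $\mu$, and $|z-z'|\le3M2^{-k_0}$. Therefore
$$\|(\Gamma_z-\Gamma_{z'})\delta_a\|\le4|z-z'|\sigma^{-2}\le1/(2M).$$
The same set $\mathcal G$ shows that $H$ is $z$-regular. ∎

Let $\Omega$ be the event that $\Omega_0$ holds and no pair with $s=n_*$ is faulty. For $Q$ large it has probability $1-o(1)$.

Call a scale $s\in[n_0,n_*)$ *safe* for $x$ if:

* $X(x,1000n_*)$ is a tree;
* $x$ is $s$-tame;
* no pair $(v',r;v,s)$ with $v,v'\in\mathcal B(x,400s)$ is faulty.

Let $n_x$ be the least $n\in[n_0,n_*]$ such that all scales in $[n,n_*)$ are safe for $x$.

**Lemma 10.** For $n\ge n_0$, we have $\mathbb E[1_\Omega\#\{x:n_x>n\}]\le CNe^{-Bn/4}$.

*Proof.* Condition on the pieces and references of a faulty pair at scale $s$. A path between the pieces, with interior outside both, uses only unexposed pairs. Hence $\operatorname{dist}(v,v')\le2\kappa s$ has conditional probability at most $2\kappa s\,e^{2bs}d^{2\kappa s}/N$.

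If $x$ is $s$-tame and $v,v'\in\mathcal B(x,400s)$, then this distance bound holds. Moreover $x\in\mathcal B(v,400s)\subset\mathcal B(x,800s)$, so each pair affects at most $e^{bs}$ tame vertices $x$. The expected number of tame vertices affected at scale $s$ is at most
$$N\cdot2\kappa s^2e^{3bs}d^{2\kappa s}M_s^{-1/2}\le Ne^{-Bs}.$$
Together with Lemma 8 and the bound on surplus edges, the expectation is at most $N\big(dN^{-4/5}+3\sum_{s\ge n}e^{-Bs}\big)$. This suffices, since only $n<n_*$ matters. ∎

## 5. Excluding two distant peaks

Fix an eigenvalue $\lambda$ of $G$ with $|\lambda|\ge E_0$. Put
$$\phi(a)=\|P_\lambda\delta_a\|,\qquad\Phi(v)=\max_{\operatorname{st}(v)}\phi.$$
The next statement is deterministic.

**Proposition 11.** Assume $\Omega$ and $n_x\le n\le n_*$. Suppose that $\rho(x,y)\ge100n$, and also $\rho(x,y)\le200n$ if $n<n_*$. If $\phi(x),\phi(y)\ge M_n^{-1/10}$, then the $\lambda$-block of $x$ lies in $\mathcal B(x,18n)$.

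*Proof.* **Step 1: local scales.** For every vertex $v$ set
$$s(v)=\min\{n_*,\max\{n,\lfloor\rho(x,v)/300\rfloor\}\},\qquad X_v=X(v,20s(v)),\qquad H_v=H(v,s(v)).$$
Then $s(x)=s(y)=n$. If $s=s(v)<n_*$, then $v\in\mathcal B(x,400s)$ and $X_v\subset X(x,1000s)$. So every $X_v$ is admissible.

The vertices of $X_v$ lie in $\mathcal B(v,21s)$. If $s=n$, one of $\rho(v,x),\rho(v,y)$ is at least $50n$. If $s>n$, then $\rho(v,x)\ge300s$. In either case $X_v$ is disjoint from $X_x$ or from $X_y$. The resulting pair is not faulty, so:

$(*)$ For each $v$ there is $x'\in\{x,y\}$ such that $H_v$ is $z$-regular for all $z\in\mathcal Z_{s(v)}(H_{x'})$. For $v=x$ we can take $x'=y$, and conversely.

**Step 2: cycles.** Call a junction *marked* if it lies on no short cycle. Fix $v$ and let $s=s(v)$. Let $\mathcal D_v$ be the set of ends of paths from $v$ with at most $5s$ marked vertices. We claim that:

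* $\mathcal D_v\subset\mathcal B(v,18s)$;
* $G$ and $H_v$ have the same edges at $\mathcal D_v$;
* the marked vertices of $\mathcal D_v$ are off-cycle junctions of $H_v$.

If no short cycle meets $\mathcal B(v,6s)$, then $\mathcal D_v=\mathcal B(v,5s)$. The claims follow from (4), since $s>m$ and any cycle of $H_v$ is short.

If a short cycle meets that ball, then $s=n_*$, because otherwise $X(x,1000n_*)$ would not be a tree. The cycle lies in $\mathcal B(v,19s)$, so $H_v\supset X_v$. It is the only cycle in $X(v,1000s)$. Thus at most $13s$ junctions of $\mathcal B(v,19s)$ are unmarked, and the claims follow again.

In particular, all paths from $v$ to $w$ inside $\mathcal D_v$ have the same number $\nu(w)\le5s$ of marked vertices.

**Step 3: a separating set.** A *test path* is a path from some vertex $v$ with exactly $s(v)$ marked vertices. Let $\tau\in[0,1]$ be the largest number such that some test path has $\Phi\ge\tau$ on at least half of its marked vertices. Put $\tau=0$ if there is no test path. Then every test path has $\Phi\le\tau$ on more than half of its marked vertices.

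Suppose that $H_v$ is $z$-regular, with set $\mathcal G$ and resolvent $\Gamma$. Define
$$\Pi=\{w\in\mathcal D_v\cap\mathcal G:\ \nu(w)\ge2s,\ \Phi(w)\le\tau\}.$$
Every path from $v$ meets $\Pi$ before leaving $\mathcal D_v$. Indeed, it first passes $5s$ marked vertices. If $w$ is the $2s$-th of them, then $\rho(v,w)\le18s$, so $s/2\le s(w)\le2s$. The path therefore contains a test path from $w$ inside $\mathcal D_v$. More than $s/4$ of its marked vertices have $\Phi\le\tau$, and by (R2) one of these lies in $\mathcal G$.

So the component $V$ of $v$ in $G-\Pi$ lies in $\mathcal D_v$. It contains every vertex with $\nu<2s$, and at most $e^{bs}$ edges leave it. For $a\in V$, apply Green's identity to $\Gamma\delta_a$ and a unit $\lambda$-eigenvector $\psi$ with $|\psi(a)|=\phi(a)$. Since $|\psi|\le\phi$ everywhere,
$$\phi(a)\le|z-\lambda|\,\|\Gamma\delta_a\|+2e^{bs}\tau\max_{w\in\Pi,\ a'\in\operatorname{st}(w)}|\Gamma(a,a')|.\tag{5}$$

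**Step 4: the two peaks determine the energy.** Write $M=M_n$ and
$$\Delta=\max\{\operatorname{dist}(\lambda,\operatorname{spec}H_x),\operatorname{dist}(\lambda,\operatorname{spec}H_y)\}.$$
We claim that
$$\Delta\le M^{1/2}\tau^2.\tag{6}$$
We have $|\lambda|\phi(x)=\|P_\lambda A\delta_x\|\le e^{bn}$. Testing $A_{H_x}-\lambda$ on $\delta_x$, and likewise at $y$, gives $\Delta\le|\lambda|+e^{bn}\le M^{1/5}$.

Assume $\Delta>0$. The rest of this step is symmetric in $x$ and $y$, so suppose the maximum is attained at $x$. Choose $\eta=2^{-k}\le1$ with $\frac12\Delta M^{-1/5}<\eta\le\Delta M^{-1/5}$. Since $\operatorname{spec}H_y$ has a point within $\Delta$ of $\lambda$, there is $z\in\mathcal Z_n(H_y)$ with $\operatorname{Im}z=\eta$ and $|z-\lambda|\le2\eta$.

By $(*)$, the graph $H_x$ is $z$-regular. Its resolvent has norm at most $2/\Delta$. By (R1) and Ward's inequality, the maximum in (5) is at most $\eta^{-1/2}$. So (5), with $a=v=x$, gives
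$$M^{-1/10}\le4M^{-1/5}+2e^{bn}\tau\eta^{-1/2}.$$
Hence $\Delta\le2M^{1/5}\eta\le32e^{2bn}M^{2/5}\tau^2$, which proves (6).

**Step 5: $\tau=0$.** Suppose $\tau>0$. Take a test path attaining $\tau$, starting at $v$, and put $s=s(v)$. Choose $\eta=2^{-k}\in(\tau^2/128,\tau^2/64]$, and take $x'$ from $(*)$.

By (6), $\Delta/\eta\le128M^{1/2}<M_s-1$. So there is $z\in\mathcal Z_s(H_{x'})$ with $\operatorname{Im}z=\eta$ and $|z-\lambda|\le2\eta$, and $H_v$ is $z$-regular.

By (R2), the test path contains a vertex $w\in\mathcal G$ with $\Phi(w)\ge\tau$. Since $\nu(w)\le s$, we have $\operatorname{st}(w)\subset V$, and every path in $\mathcal D_v$ from $w$ to $\Pi$ has at least $s$ marked vertices. Apply (5) at a vertex $a\in\operatorname{st}(w)$ with $\phi(a)\ge\tau$. Using (R1), Ward's inequality and (R3),
$$\tau\le2\sqrt\eta+2e^{bs}M_s^{-1}\tau\le\tau/2,$$
a contradiction.

Thus $\tau=0$. Every path from $x$ that leaves $\mathcal D_x$ begins with a test path, and so passes through a vertex with $\Phi=0$. All edges at that vertex are deleted when the blocks are formed. The block of $x$ therefore lies in $\mathcal D_x\subset\mathcal B(x,18n)$. ∎

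## 6. Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1.** Put $U_x=\mathcal B(x,100n_x)$ and $c=B/(32\kappa)$. On $\Omega$, the vertex $x$ is $n$-tame for all $n_x\le n\le n_*$. Hence $|U_x|\le N^{1/D}$ and
$$|U_x|^De^{c\operatorname{diam}U_x}\le e^{(bD+2c\kappa)n_x}\le e^{Bn_x/8}.$$
Lemma 10 gives the moment bound.

Let $\psi$ be primitive, with maximum at $x$. For $y\notin U_x$ in its support, put $n=\min\{n_*,\lfloor\rho(x,y)/100\rfloor\}$. Since $x$ and $y$ lie in the same block and $\phi\ge|\psi|$, Proposition 11 gives $|\psi(y)|<e^{-Qn/10}$.

A value $n<n_*$ is shared by at most $e^{bn}$ vertices $y$, all within distance $\kappa n$ of $x$. The value $n=n_*$ is shared by at most $N\le e^{Bn}$ vertices, all within distance $C_2Bn$. For $Q$ large, each $n$ therefore contributes at most $e^{-Qn/20}$ to the weighted sum. This proves the bound $1/2$, and also
$$\sum_{y\notin\mathcal B(x,100n_*)}|\psi(y)|\le N^{-D}.\tag{7}$$

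The auxiliary randomness in the references can be removed. Keep those $G$ with $\mathbb P(\Omega\mid G)\ge1/2$, and for each choose an outcome in $\Omega$ minimizing the sum in the moment bound. ∎

**Proof of Corollary 2.** Take an orthonormal primitive eigenbasis. Below, $\psi$ runs over its members with $|\lambda|\ge E_0$.

If $\psi$ has its maximum at $x$, then $\|\psi|_{U_x}\|^2\ge1/2$. By orthonormality, at most $2|U_x|$ basis vectors have their maximum at $x$. Each satisfies
$$\sum_ye^{\frac c2\operatorname{dist}(x,y)}|\psi(y)|\le2|U_x|e^{\frac c2\operatorname{diam}U_x}.$$
Thus
$$\sum_\psi\sum_{y,y'}e^{\frac c2\operatorname{dist}(y,y')}|\psi(y)\psi(y')|\le8\sum_x|U_x|^3e^{c\operatorname{diam}U_x}.$$
This proves (a), and also $\mathbb E[1_\Omega\sum_\psi\|\psi\|_1]=O(N)$.

For (b), recall that the PGW adjacency operator is almost surely essentially self-adjoint. The spectral measure $\mu_x$ of $G$ at a uniform vertex converges in law to the root spectral measure $\mu_o$ of the tree [BL, BLS]. The functional
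$$F_k(\mu)=\sup_{|\Sigma|\le k}\mu([-E_0,E_0]\cup\Sigma)$$
is upper semicontinuous under weak convergence of probability measures. At most $k$ basis vectors have $|\psi(x)|^2\ge1/k$, so
$$1-F_k(\mu_x)\le k^{-1/2}\sum_\psi|\psi(x)|.$$
Averaging and letting $N\to\infty$ gives $\mathbb EF_k(\mu_o)\ge1-O(k^{-1/2})$. So $\mu_o$ is almost surely purely atomic outside $[-E_0,E_0]$. The PGW tree is unimodular, so a property holding almost surely at the root holds almost surely at every vertex [AL]. ∎

## 7. Proof of Theorem 3

**(a)** Fix $\beta\in(1/(k+1),\alpha)$ and $\delta>0$ with $\sqrt\beta+3\sqrt\delta<\sqrt\alpha$. A *hub* is a vertex of degree at least $\beta\mathfrak u$. We use the construction above with $D$ large.

In exploring $X(x,1000n_*)$ we examine at most $N^{1/D}$ vertices. Their numbers of new neighbours are dominated by independent Bin$(N,d/N)$ variables, independent of the tests for surplus edges. For fixed $t>0$, such a variable is at least $t\mathfrak u-2$ with probability $N^{-t+o(1)}$. By a union bound, whp all degrees are $O(\mathfrak u)$ and no ball $\mathcal B(x,1000n_*)$ contains any of the following:

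* $k+1$ hubs;
* $\lceil2/\delta\rceil$ vertices of degree at least $\delta\mathfrak u$;
* both a hub and a cycle.

Let $x$ maximize $|\psi|$, let $\mathcal B=\mathcal B(x,200n_*)$, and let $Y$ be the set of hubs in $\mathcal B$. After deleting $O(1)$ edges, the graph $\mathcal B\setminus Y$ is the union of a forest of degree at most $\delta\mathfrak u$ and a family of disjoint stars of degree at most $\beta\mathfrak u$. Its adjacency matrix therefore satisfies
$$\|A'\|\le\sqrt{\beta\mathfrak u}+2\sqrt{\delta\mathfrak u}+O(1)\le(1-c')|\lambda|\tag{8}$$
for a constant $c'>0$. By (7), $\psi|_{\mathcal B}$ satisfies the eigenvalue equation of $\mathcal B$ up to an error of norm $N^{1-D}$. So $Y\neq\emptyset$, and $\mathcal B$ is a tree.

Let $S_r$ be the set of vertices at distance $r$ from $Y$ in $\mathcal B$. By (3), $|S_r|=O(\log N)$ for fixed $r$. Each component of $\bigcup_{j>r}S_j$ is joined to $S_r$ by at most $k$ edges. By (8), the norm of $\psi$ on such a component is at most
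$$C|\lambda|^{-1}\big(\max_{S_r}|\psi|+N^{1-D}\big).$$
Induction on $r$, together with (7), gives the pointwise bound.

Summing over components for $r=1$, the norm of $\psi$ outside $Y\cup S_1$ is $O(\epsilon_N)$, where $\epsilon_N=\sqrt{\log N}/\mathfrak u=\mathfrak u^{-1/2+o(1)}$. There are $O(1)$ edges inside $Y$ or inside $S_1$. A hub with a neighbour outside $\mathcal B$ has negligible amplitude, by (7). The eigenvalue equation on $S_1$ and (8) now give the approximation with error $O(\epsilon_N)$.

For the count, take $\alpha<1$ and $t=\lceil\alpha\mathfrak u\rceil$. The number of components isomorphic to the star $K_{1,t}$ has mean $N^{1-\alpha+o(1)}$, and it is concentrated by the second moment method. Each has eigenvalues $\pm\sqrt t$. Now take $\alpha$ close to $1/(k+1)$.

**(b)** Apply (a) with $k=1$, so $Y=\{y\}$. Since $\deg y=O(\lambda^2)$, normalization gives $|\psi(y)|\asymp1$. The eigenvalue equation at $y$ gives $\deg y=\lambda^2(1+O(\epsilon_N))$. This yields the stated profile, and shows that $x=y$.

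The ball of radius $r$ around $y$ is a tree, and $\lambda_r(y)\ge\sqrt{\deg y}$. Its unit eigenvector $\psi_r$ with eigenvalue $\operatorname{sgn}(\lambda)\lambda_r(y)$ obeys the same estimates, by (8). So $|\langle\psi,\psi_r\rangle|=1-o(1)$. Green's identity gives
$$\big||\lambda|-\lambda_r(y)\big|\le2|S_{r+1}|\max_{S_{r+1}}|\psi|\max_{S_r}|\psi_r|=O(\mathfrak u^{-r-1/2}\log N).$$

Suppose that $\lambda$ is multiple in a component. Take two orthogonal primitive eigenvectors $\psi,\psi'$ there. By their profiles, their hubs $y,y'$ differ, so $\rho(y,y')>1000n_*$. By Proposition 11, $\psi$ is supported in $\mathcal B(y,18n_*)$.

Every component of the graph induced on this support has eigenvalue $\lambda$, so it contains $y$ by (8). The support is therefore connected. Since $\mathcal B$ is a tree, a vertex outside the support and adjacent to it would have exactly one neighbour in it, violating the eigenvalue equation. So the support is the whole component. This is impossible, because it omits $y'$.

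**(c)** Let $t=\lceil\alpha\mathfrak u\rceil$. Write $G=G_1\cup G_2$ as a union of independent Erdős–Rényi graphs, with $G_1$ of mean degree in $(1,d)$. Fix $\gamma\in(k/(k+1),1-\alpha)$. Whp $G_1$ has a component of linear size, and we can select $\lfloor N^\gamma\rfloor$ of its components isomorphic to $K_{1,t}$.

Expose the edges of $G_2$ between the selected stars and all other vertices. Independently, with probability $e^{-O(t)}=N^{-o(1)}$, a star receives exactly one edge, joining its centre to a uniform vertex of the giant component of $G_1$. Since $N^{\gamma-o(1)}\gg N^{k/(k+1)}$, the birthday estimate shows that whp some $k+1$ stars attach to the same vertex. The remaining edges of $G_2$ meet these $k+1$ stars with probability $O(t^2N^{\gamma-1})=o(1)$.

Combine their Perron vectors with coefficients $k,-1,\dots,-1$. The contributions at the common vertex cancel, so after normalization we have a primitive eigenvector of the giant component with eigenvalue $\sqrt t$. It has $k+1$ entries bounded away from zero. The approximation in (a) allows at most $k$. ∎

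## References

[AB] A. Arras, C. Bordenave, *Existence of absolutely continuous spectrum for Galton–Watson random trees*, Comm. Math. Phys. 403 (2023).

[ADK21] J. Alt, R. Ducatez, A. Knowles, *Delocalization transition for critical Erdős–Rényi graphs*, Comm. Math. Phys. 388 (2021).

[ADK23] J. Alt, R. Ducatez, A. Knowles, *Poisson statistics and localization at the spectral edge of sparse Erdős–Rényi graphs*, Ann. Probab. 51 (2023).

[ADK24] J. Alt, R. Ducatez, A. Knowles, *Localized phase for the Erdős–Rényi graph*, Comm. Math. Phys. (2024), arXiv:2305.16294.

[ADK26] J. Alt, R. Ducatez, A. Knowles, *Quantum dynamics on the sparse Erdős–Rényi graph*, arXiv:2610.35867.

[AL] D. Aldous, R. Lyons, *Processes on unimodular random networks*, Electron. J. Probab. 12 (2007).

[BK] T. Buc-d'Alché, A. Knowles, *Semilocalization for inhomogeneous random graphs*, arXiv:2604.11682.

[BL] C. Bordenave, M. Lelarge, *Resolvent of large random graphs*, Random Structures Algorithms 37 (2010).

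[BLS] C. Bordenave, M. Lelarge, J. Salez, *The rank of diluted random graphs*, Ann. Probab. 39 (2011).

[BSV] C. Bordenave, A. Sen, B. Virág, *Mean quantum percolation*, J. Eur. Math. Soc. 19 (2017).

[DK] H. von Dreifus, A. Klein, *A new proof of localization in the Anderson tight binding model*, Comm. Math. Phys. 124 (1989).

[HM] E. Hiesmayr, T. McKenzie, *The spectral edge of constant degree Erdős–Rényi graphs*, arXiv:2309.11007.

[KS] M. Krivelevich, B. Sudakov, *The largest eigenvalue of sparse random graphs*, Combin. Probab. Comput. 12 (2003).

[RW] O. Riordan, N. Wormald, *The diameter of sparse random graphs*, Combin. Probab. Comput. 19 (2010).

[Sa] J. Salez, *Every totally real algebraic integer is a tree eigenvalue*, J. Combin. Theory Ser. B 111 (2015).
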